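\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{sat}{Theorem}[section]
\newtheorem{lem}[sat]{Lemma}
\newtheorem{prop}[sat]{Proposition}
\newtheorem{kor}[sat]{Corollary}
\newtheorem*{defi}{Definition}
\newtheorem*{claim}{Claim}
\theoremstyle{remark}
\newtheorem*{bem}{Remark}
\numberwithin{equation}{section}

\newcommand{\BH}{\mathbb H}
\newcommand{\BR}{\mathbb R}
\newcommand{\BS}{\mathbb S}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CN}{\mathcal N}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Quasiregular extensions of quasiregular maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every non-constant quasiregular selfmap of $\BS^n$, $n\ge2$, extends to a quasiregular selfmap of $\BH^{n+1}$. This solves V\"ais\"al\"a's extension problem for maps of finite degree. The proof rests on a factorization of Sto\"ilow type: for $n\ne4$, such a map has bounded length distortion after quasiconformal changes of coordinates in its domain and target.
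\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$. A continuous map $f$ between oriented Riemannian $n$-manifolds is \emph{quasiregular} if it lies in $W^{1,n}_{\rm loc}$ and its Jacobian satisfies $\norm{Df}^n\le K J_f$ almost everywhere, for some constant $K$. It has \emph{bounded length distortion}, or is \emph{BLD}, if it is locally Lipschitz and $\norm{Df}\le K$ and $J_f\ge1/K$ almost everywhere. BLD maps are quasiregular, and they change the length of every path by at most a bounded factor \cite{MV}. We regard $\BH^{n+1}$ as the unit ball, with boundary $\BS^n$. Our main result is the following.

\begin{sat}\label{extension}
For $n\ge2$, every non-constant quasiregular map $f\colon\BS^n\to\BS^n$ is the boundary map of a map $F\colon\BH^{n+1}\to\BH^{n+1}$ which is BLD in the hyperbolic metric and continuous on the closed ball. In particular, $f$ extends to quasiregular selfmaps of the ball and of $\BS^{n+1}$.
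\end{sat}

For homeomorphisms this is the extension theorem of Ahlfors \cite{Ahlfors}, Carleson \cite{Carleson}, and Tukia and V\"ais\"al\"a \cite{TV82}. In his 1978 ICM address \cite{VaisalaICM}, V\"ais\"al\"a asked whether quasiregular selfmaps of $\BR^n$ extend to $\BR^{n+1}$. Lindquist and Pankka \cite{LP} record this question, and its counterpart for the sphere and the ball, as open problems. Theorem \ref{extension} solves the second problem. It also solves the first for all maps of finite degree, since these extend to the sphere with $f^{-1}(\infty)=\{\infty\}$.

Extensions had been constructed for special maps, notably in the work on the sharpness of Rickman's Picard theorem \cite{RickmanActa,DP}; see also \cite{PW}. For general $f$, Pankka and Souto \cite{PS} found a harmonic extension, and Lindquist and Pankka \cite{LP} a coarse extension to hyperbolic fillings. Neither construction is known to produce a branched cover.

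The proof of Tukia and V\"ais\"al\"a depends on Sullivan's deformation theory for homeomorphisms, which has no counterpart near a branch set. Branch sets can be wild \cite{HR}, and so we will not attempt to simplify the branching of $f$. We change the geometry around it instead.

\begin{sat}\label{stoilow}
Let $n\ge2$ and $n\ne4$. Every non-constant quasiregular map $f\colon\BS^n\to\BS^n$ can be written as
$$f=\beta\circ g\circ\alpha,$$
where $g\colon\BS^n\to\BS^n$ is BLD and $\alpha,\beta$ are quasiconformal homeomorphisms of $\BS^n$. A non-constant quasiregular map defined on a domain in $\BS^n$ has such a factorization, with $g$ locally defined, in a neighborhood of each point.
\end{sat}

In the plane, Sto\"ilow's theorem reduces quasiregular maps to holomorphic ones. In higher dimensions, Martin and Peltonen \cite{MP} proved a factorization through uniformly quasiregular maps, which need not be more regular than $f$. The pull-back factorization of Guo and Williams \cite{GW} has a BLD factor, but this factor is defined on a singular metric space. Theorem \ref{stoilow} shows that for $n\neq 4$ quasiregular and BLD maps have exactly the same local topology. It implies Theorem \ref{extension} in these dimensions, because the cone over a BLD map is BLD.

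The proof has three parts.
\begin{enumerate}
\item We assign new sizes to the balls centered at critical values of $f$, and to the corresponding balls in the domain. The new sizes enlarge both geometries, but keep the dimension of the two sets below $n$.
\item Every such enlargement is produced by a quasiconformal homeomorphism of the sphere.
\item Once the two sides match, the map can be made locally bi-Lipschitz over the regular values.
\end{enumerate}
These are Propositions \ref{prop-gauge}, \ref{prop-realize} and \ref{prop-straighten}. The first is modeled on Jones's factorization of weights \cite{Jones}. The third is an application of the theory of Sullivan \cite{Sullivan} and Tukia--V\"ais\"al\"a \cite{TV81}. The second belongs to the circle of the quasiconformal Jacobian problem. Maps that expand special sets were built by David and Toro \cite{DT} and by Kovalev and Maldonado \cite{KM}, and Bonk and Heinonen \cite{BH} used such maps to construct smooth quasiregular maps. Bishop \cite{Bishop} showed that for general null sets the prescribed expansion can be impossible. The sets we meet are porous, and we give a complete proof in that case.

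The map $F$ also describes the harmonic extension of \cite{PS} up to a bounded error.

\begin{kor}\label{harmonic}
The harmonic extension $H_f$ of Pankka and Souto lies at bounded distance from a BLD branched cover of $\BH^{n+1}$.
\end{kor}

\begin{bem}
Our constants depend on $f$, and we do not claim a bound in terms of its distortion and degree alone. We do not treat V\"ais\"al\"a's question for maps of infinite degree, and we do not know whether Theorem \ref{stoilow} holds for $n=4$.
\end{bem}

In Section \ref{sec-main} we state the three propositions and deduce the results above, except for the case $n=4$ of Theorem \ref{extension}. Section \ref{sec-qr} contains the facts we need on quasiregular maps, and Section \ref{sec-expand} the construction of expanding homeomorphisms. The propositions are proved in Section \ref{sec-proofs}. Section \ref{sec-four} treats dimension four.

\section*{Notation}

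Distances in $\BS^n$ are chordal, and $B(x,r)$ is an open ball. The open $r$-neighborhood of a set $E$ is $E_r$. Quasiconformal homeomorphisms preserve orientation. For a map $f$ we put
$$L_f(x,r)=\max_{|y-x|\le r}|f(y)-f(x)|.$$
We write $A\lesssim B$ if $A\le CB$ for a constant $C$ independent of the points and radii involved, and $A\asymp B$ if both $A\lesssim B$ and $B\lesssim A$. A radius is \emph{small} if it lies below a threshold independent of the center. We may lower this threshold finitely many times.

A compact set $E\subset\BS^n$ is \emph{porous} if every small ball contains a ball of comparable radius which misses $E$. Equivalently, $E$ has Assouad dimension less than $n$ \cite{Luukkainen}. Porous sets have measure zero, and finite unions of them are porous. If $q_0$ exceeds the Assouad dimension of $E$, then sorting balls by size gives
\begin{equation}\label{packing}
\sum_i r_i^{q_0}\lesssim r^{q_0}
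\end{equation}
for every family of balls $B(x_i,r_i)$, $x_i\in E$, which have bounded overlap and lie in a ball of radius $r$.

\section{Quasiregular extension}\label{sec-main}

The new sizes of balls are recorded by a gauge.

\begin{defi}
Let $E\subset\BS^n$ be compact and non-empty. A \emph{gauge} on $E$ is a positive function $\ell(x,r)$, defined for $x\in E$ and small $r$, such that for some $0<a\le b<1$ and $0<q<n$:
\begin{itemize}
\item[(G1)] $\ell(x,r)\asymp\ell(y,r)$ if $|x-y|\le r$;
\item[(G2)] $(s/r)^b\lesssim\ell(x,s)/\ell(x,r)\lesssim(s/r)^a$ if $s\le r$;
\item[(G3)] $\sum_i\ell(x_i,r_i)^q\lesssim\ell(x,r)^q$ whenever $B(x_i,r_i)\subset B(x,r)$ are disjoint balls centered on $E$.
\end{itemize}
\end{defi}

The condition $b<1$ says that $\ell$ magnifies small balls, while $q<n$ says that there is room for the magnified balls.

\begin{prop}\label{prop-gauge}
Let $f\colon U\to V$ be a proper quasiregular map between domains in $\BS^n$, and let $E\subset V$ be compact, porous and non-empty. There is a gauge $\ell$ on $E$ for which
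$$\tilde\ell(x,r)=\ell\big(f(x),L_f(x,r)\big)$$
is a gauge on $f^{-1}(E)$.
\end{prop}

\begin{prop}\label{prop-realize}
For every gauge $\ell$ on a compact set $E\subset\BS^n$ there is a quasiconformal homeomorphism $\alpha$ of $\BS^n$ with $L_\alpha(x,r)\asymp\ell(x,r)$ for $x\in E$ and small $r$.
\end{prop}

For the third proposition, let $\Omega,\Omega'\subsetneq\BS^p$ be open, and let $\delta,\delta'$ denote the distances to their complements. Adapting the terminology of \cite{TV81}, we call $g\colon\Omega\to\Omega'$ \emph{locally solid} if there are $c>0$ and homeomorphisms $\eta_1,\eta_2$ of $[0,\infty)$ such that
$$\eta_1\left(\frac{|x-y|}{\delta(x)}\right)\le\frac{|g(x)-g(y)|}{\delta'(g(x))}\le\eta_2\left(\frac{|x-y|}{\delta(x)}\right)\quad\text{whenever }|x-y|\le c\,\delta(x).$$

\begin{prop}\label{prop-straighten}
Let $p\ne4$ and let $g\colon\Omega\to\Omega'$ be locally solid. There is a homeomorphism $\psi$ of $\Omega$ with $|\psi(x)-x|\le\delta(x)/2$ such that $g\circ\psi$ is locally bi-Lipschitz and, for almost every $x$, all singular values of $D(g\circ\psi)(x)$ are $\asymp\delta'(g(x))/\delta(x)$.
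\end{prop}

The bound on its displacement implies that $\psi$ preserves orientation. We now assume these propositions, as well as Lemmas \ref{lem-distortion} and \ref{lem-porous} below. The first two propositions give the following statement in every dimension.

\begin{lem}\label{lem-rough}
Let $f\colon U\to V$ be a proper quasiregular map between domains in $\BS^n$. Let $D$ be a ball with $\bar D\subset V$, or let $D=V=\BS^n$. There are quasiconformal homeomorphisms $\alpha,\beta$ of $\BS^n$ and a non-empty compact set $E$ with the following properties. Put $g=\beta\circ f\circ\alpha^{-1}$, $\tilde E=g^{-1}(E)$, $\Omega'=\beta(D)\setminus E$ and $\Omega=g^{-1}(\Omega')$. Then $\tilde E$ is porous, $g\colon\Omega\to\Omega'$ is a covering, and
\begin{enumerate}
\item $L_g(x,r)\asymp r$ if $x\in\Omega\cup\tilde E$, $r$ is small and $\delta(x)\lesssim r$;
\item $\delta'(g(x))\asymp\delta(x)$ for $x\in\Omega$;
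\item for some $c>0$, $|g(x)-g(y)|\asymp L_g(x,|x-y|)$ if $|x-y|\le c\,\delta(x)$.
\end{enumerate}
In particular $g\colon\Omega\to\Omega'$ is locally solid.
\end{lem}

\begin{proof}
Let $E^0$ consist of $\partial D$, the critical values of $f$ in $\bar D$, and one further point of $D$. This set is compact, and it is porous by Lemma \ref{lem-porous}. Take the gauges $\ell$ on $E^0$ and $\tilde\ell$ on $f^{-1}(E^0)$ from Proposition \ref{prop-gauge}. Let $\beta$ and $\alpha$ realize them as in Proposition \ref{prop-realize}, and put $E=\beta(E^0)$. Then $g$ is a covering over $\Omega'$, and $\tilde E$ is porous by Lemma \ref{lem-porous}. Moreover $\delta=\dist(\cdot,\tilde E)$ on $\Omega$ and $\delta'=\dist(\cdot,E)$ on $\Omega'$.

For $x\in f^{-1}(E^0)$, the chain rule \eqref{chain} applied to $g\circ\alpha=\beta\circ f$ gives
$$L_g\big(\alpha(x),L_\alpha(x,r)\big)\asymp L_\beta\big(f(x),L_f(x,r)\big)\asymp\tilde\ell(x,r)\asymp L_\alpha(x,r).$$
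This proves (1) on $\tilde E$. The general case follows from Lemma \ref{lem-distortion}(1),(2).

By compactness, it suffices to prove (2) for small $\delta(x)$. The closed ball of radius $\delta(x)$ about $x$ meets $\tilde E$, so $\delta'(g(x))\le L_g(x,\delta(x))$. The open ball is mapped into $\Omega'$, so Lemma \ref{lem-distortion}(3) gives $\delta'(g(x))\gtrsim L_g(x,\delta(x))$. Now apply (1).

Let $W$ be the component of $g^{-1}(B(g(x),\delta'(g(x))))$ containing $x$. The map $g$ sends $W$ homeomorphically onto this ball. By (1), (2) and Lemma \ref{lem-distortion}(1), $W$ contains the closed ball of radius $c\,\delta(x)$ about $x$ if $c$ is small. Let $y$ be in that ball and $r=|x-y|$. If $|g(y)-g(x)|$ were a sufficiently small multiple of $L_g(x,r)$, then $y$ would lie in the component in Lemma \ref{lem-distortion}(3), and hence in the open ball $B(x,r)$. This is absurd, and (3) follows. Local solidity follows from (1)--(3) and Lemma \ref{lem-distortion}(1).
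\end{proof}

\begin{proof}[Proof of Theorem \ref{stoilow}]
For the first assertion apply Lemma \ref{lem-rough} with $D=\BS^n$. For the second, restrict $f$ to a normal neighborhood of the given point, so that it becomes proper, and let $D$ be a small ball about the image of the point.

Let $\psi$ be given by Proposition \ref{prop-straighten}, and extend it by the identity to a homeomorphism of $\BS^n$. In $\Omega$ it is locally the composition of a uniformly bi-Lipschitz map with a branch of $g^{-1}$, so its linear dilatation is bounded there. If $x\notin\Omega$, then $|\psi(y)-y|\le|y-x|/2$ for all $y$, so the linear dilatation at $x$ is at most $3$. By the metric definition \cite{VaisalaBook}, $\psi$ is quasiconformal.

Hence $g\circ\psi$ is quasiregular on $g^{-1}(\beta(D))$. Since $\tilde E$ is a null set, Lemma \ref{lem-rough}(2) shows that its singular values are $\asymp1$ almost everywhere. Thus $g\circ\psi$ is BLD, and $f=\beta^{-1}\circ(g\circ\psi)\circ(\psi^{-1}\circ\alpha)$ is the required factorization.
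\end{proof}

\begin{proof}[Proof of Theorem \ref{extension} for $n\ne4$]
Write $f=\beta\circ g\circ\alpha$ as in Theorem \ref{stoilow}. By Tukia and V\"ais\"al\"a \cite{TV82}, every quasiconformal homeomorphism of $\BS^n$ extends to a homeomorphism of the closed ball which is bi-Lipschitz in the hyperbolic metric. Extend $\alpha$ and $\beta$ in this way, and extend $g$ by $tx\mapsto tg(x)$ for $x\in\BS^n$ and $0\le t\le1$. The last map is BLD in the Euclidean metric and preserves the distance to the origin. It is therefore BLD in the hyperbolic metric. Let $F$ be the composition of the three extensions.

In every dimension, the last sentence of the theorem follows from the first. Indeed, $F$ is quasiregular in the Euclidean metric. It is proper, so it has finite degree and $\int\norm{DF}^{n+1}\lesssim\int J_F<\infty$. Reflection in $\BS^n$ thus gives a continuous map of $\BS^{n+1}$ of class $W^{1,n+1}$, which is quasiregular.
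\end{proof}

\begin{proof}[Proof of Corollary \ref{harmonic}]
The map $H_f$ is constructed in \cite{PS} at bounded distance from the barycentric extension $F_f$. Here $F_f(x)$ is the barycenter of the image under $f$ of the visual measure at $x$. Suppose that the distance between $F(x_m)$ and $F_f(x_m)$ tends to infinity. Composing with isometries, we obtain uniformly BLD maps $F_m$ fixing the origin, with boundary maps $f_m$, such that $F_{f_m}(0)$ leaves every compact set.

Reflect the maps $F_m$ to $\BS^{n+1}$. They have bounded distortion and fixed degree. By \cite[Proposition 1.2]{PS}, a subsequence converges locally uniformly, outside a finite set, to a quasiregular map of $\BS^{n+1}$. The limit preserves both $\BH^{n+1}$ and $\BS^n$, so it is non-constant and has finite fibers. The images of the visual measure at $0$ under $f_m$ therefore converge to a measure without atoms. Their barycenters $F_{f_m}(0)$ then converge in $\BH^{n+1}$, a contradiction.
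\end{proof}

\section{Quasiregular maps}\label{sec-qr}

In this section $f\colon U\to V$ is a proper quasiregular map between domains in $\BS^n$, and $d$ is its degree. We use the following facts from \cite{RickmanBook}. The map $f$ is discrete, open and sense-preserving, and its fibers have at most $d$ points. If $B\subset V$ is a domain, then each component of $f^{-1}(B)$ is mapped onto $B$, so there are at most $d$ components. The \emph{critical values}, that is, the images of the points where $f$ is not a local homeomorphism, form a closed subset of $V$. Over its complement $f$ is a covering.

Since $f$ is open, $L_f(x,r)$ is continuous and strictly increasing for small $r$. We denote its inverse function by $\lambda(x,s)$.

The two lemmas below are essentially known; compare \cite{GW,LP} for the first and \cite{Sarvas,BH} for the second. We prove them in the form we need.

\begin{lem}\label{lem-distortion}
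Let $X\subset U$ be compact. There are $c>0$ and $0<\mu\le1\le\nu$ such that, for $x\in X$ and small $r$:
\begin{enumerate}
\item $(s/r)^\nu\lesssim L_f(x,s)/L_f(x,r)\lesssim(s/r)^\mu$ for $s\le r$;
\item $L_f(x',r)\asymp L_f(x,r)$ if $|x-x'|\le r$;
\item the component of $f^{-1}(B(f(x),cL_f(x,r)))$ containing $x$ lies in $B(x,r)$, and so $f(B(x,r))\supset B(f(x),cL_f(x,r))$;
\item $f$ is injective on some ball of radius $cr$ contained in $B(x,r)$.
\end{enumerate}
\end{lem}

\begin{proof}
Replace $X$ by a compact neighborhood, and let $x_j\in X$ and $r_j\to0$. Use stereographic coordinates in which $B(x_j,r_j)$ and $B(f(x_j),L_f(x_j,r_j))$ become the unit ball, with their centers at the origin. We obtain uniformly quasiregular maps $f_j$ of multiplicity at most $d$, defined on larger and larger balls. They satisfy $f_j(0)=0$ and $\max_{|x|\le1}|f_j(x)|=1$.

Fix $R>1$ and let $M_j=\max_{|x|\le R}|f_j(x)|$. By the maximum principle, $|f_j|>M_j$ on a path joining $B(0,4R/3)$ to the sphere of radius $5R/3$. The curves in $B(0,2R)$ joining this path to the unit ball have modulus at least $c(n,R)>0$. Their images have modulus $\lesssim(\log M_j)^{1-n}$. The $K_O$-inequality \cite[Theorem II.2.4]{RickmanBook} therefore bounds $M_j$. Hence a subsequence of $(f_j)$ converges locally uniformly to a quasiregular map $h$ of $\BR^n$, which is non-constant by the normalization.

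This compactness gives $L_f(x,2r)\lesssim L_f(x,r)$, and $L_f(x,cr)\le L_f(x,r)/2$ for some $c>0$. Iteration yields (1), and (2) follows from $L_f(x',r)\le2L_f(x,2r)$. If (3) failed, we could choose the $f_j$ tending uniformly to $0$ on paths from the origin to the unit sphere. Then $h$ would vanish on a non-degenerate continuum, contradicting discreteness.

Finally, $h$ is injective on some closed ball $\bar B\subset B(0,1)$. Let $B'$ be the concentric ball of half the radius. For large $j$, the map $f_j|_B$ has degree one over each point of $f_j(B')$. Local indices are positive, so $f_j$ is injective on $B'$. This rules out a sequence of counterexamples to (4).
\end{proof}

Parts (1) and (3) imply the chain rule
\begin{equation}\label{chain}
L_{f_1\circ f_2}(x,r)\asymp L_{f_1}\big(f_2(x),L_{f_2}(x,r)\big)
\end{equation}
on compact sets, for any two such maps.

\begin{lem}\label{lem-porous}
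The critical values of $f$ in a compact subset of $V$ form a porous set. If $E\subset V$ is compact and porous, then so is $f^{-1}(E)$.
\end{lem}

\begin{proof}
Let $B=B(y,s)$ be a small ball meeting the given compact set. Call a component of $f^{-1}(B)$ \emph{good} if $f$ is injective on it. If all components are good, then $B$ contains no critical value.

Otherwise, choose a preimage $x$ of $y$ in a component $W$ which is not good, and put $r=\lambda(x,s/2)$. Then $B(x,r)\subset W$. By Lemma \ref{lem-distortion}(4), $f$ is injective on a ball $B(x',cr)\subset B(x,r)$. By the other parts of that lemma, there is a ball $B'\subset B$ about $f(x')$, of radius $\asymp s$, whose preimage has a component inside $B(x',cr)$. Each good component for $B$ also contains a good component for $B'$. So the number of good components has increased. After at most $d$ steps we reach a ball of radius $\asymp s$ without critical values.

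For the second assertion, let $B(x,r)$ be a small ball meeting $f^{-1}(E)$. The set $f(B(x,r/2))$ contains a ball of radius $\asymp L_f(x,r)$. Hence it contains a ball of comparable radius that misses $E$. Let $x'\in B(x,r/2)$ be a preimage of the center of the latter. By Lemma \ref{lem-distortion}(1),(2), a ball about $x'$ of radius $\asymp r$ misses $f^{-1}(E)$.
\end{proof}

\section{Expanding a porous set}\label{sec-expand}

In this section we work in $\BR^n$ and produce expansion at a slow rate.

\begin{prop}\label{prop-slow}
For $0<\varepsilon\le1/2$ there is $\theta=\theta(n,\varepsilon)>0$ with the following property. Let $E\subset\BR^n$ be compact. Suppose that, for $x\in E$ and small $s\le r$, the set $E\cap B(x,r)$ can be covered by $\lesssim(r/s)^{n-\varepsilon}$ balls of radius $s$. Let $w(x,r)$ be a positive function which satisfies {\rm(G1)} and, for some $\theta'>0$,
$$(r/s)^{\theta'}\lesssim w(x,s)/w(x,r)\lesssim(r/s)^\theta\qquad(s\le r).$$
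Then there is a quasiconformal homeomorphism $\alpha$ of $\BR^n$, equal to the identity outside a compact set, with $L_\alpha(x,r)\asymp r\,w(x,r)$ for $x\in E$ and small $r$.
\end{prop}

It is important that $\theta$ does not depend on the implicit constants in the hypotheses, since we will apply the proposition repeatedly.

The idea is to control only the Jacobian and the norm of the differential, which together bound the distortion. At each scale we raise the Jacobian near $E$ by moving points in the direction that the current map stretches least. This has little effect on the norm. It requires that $E$ be thin along lines, which we arrange by a small random perturbation.

In the next two lemmas, $\rho$ is the reciprocal of an integer. It is assumed sufficiently small in terms of $n$, $\varepsilon$ and $A$. The constants $C$ and $N$ depend only on $n$.

\subsection{Thinness along lines}

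We use the Lov\'asz local lemma \cite[Corollary 5.1.2]{AS}. Suppose that each of finitely many events has probability at most $p$ and is mutually independent of all but $k$ of the others. If $ep(k+1)\le1$, then with positive probability none of the events occurs.

\begin{lem}\label{lem-lines}
Let $E\subset\BR^n$ be compact, and suppose that $E_{10\rho}$ meets each unit ball in measure at most $A\rho^\varepsilon$. There is a smooth diffeomorphism $S$ of $\BR^n$, equal to the identity outside $E_C$, with
$$|S-\id|\le\tfrac1{10},\qquad\norm{DS-I}\le\tfrac12,\qquad\norm{D^2S}\le C,$$
such that every segment of length $1/\rho$ meets $S^{-1}(E_{3\rho})$ in length at most $\rho^{\varepsilon/2-1}$.
\end{lem}

\begin{proof}
Fix a smooth function $\chi$ supported in $(-1,1)^n$ and equal to $1$ on $[-\frac12,\frac12]^n$. Put
$$S(x)=x+\sum_z\chi(x-z)\,\xi_z.$$
The sum is over the points $z\in\BZ^n$ within distance $1+\sqrt n$ of $E$. The vectors $\xi_z$ are independent and uniformly distributed in $B(0,c)$. For small $c=c(n)$, every such $S$ is a diffeomorphism satisfying the displayed bounds.

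For each $x$, the probability that $S(x)\in E_{10\rho}$ is at most $CA\rho^\varepsilon$. Indeed, it vanishes if $\dist(x,E)>1$. Otherwise, condition on all the vectors except the one at a lattice point nearest to $x$. Then $S(x)$ is uniformly distributed in a ball of radius $c$.

Cut a segment $\sigma$ of length $1/\rho$ into unit segments. Let $X_i\in[0,1]$ be the length of the part of the $i$-th one that is mapped into $E_{10\rho}$. Then $\mathbb E\,e^{X_i}\le1+2\,\mathbb EX_i\le\exp(CA\rho^\varepsilon)$. The variables $X_i$ split into $m=m(n)$ families, each consisting of independent variables. Markov's inequality, applied to the exponential of the sum in each family, gives
$$\mathbb P\Big(\sum_iX_i>\rho^{\varepsilon/2-1}\Big)\le m\exp\big(CA\rho^{\varepsilon-1}-\rho^{\varepsilon/2-1}/m\big)\le\exp(-\rho^{-1/2}).$$

Consider this event for the segments $\sigma$ which start in $(\rho/n)\BZ^n$ and whose directions lie in a fixed maximal $\rho^2$-separated set of unit vectors. Only the finitely many segments near $E$ matter. Each event depends only on the $\xi_z$ with $\dist(z,\sigma)\le\sqrt n$. It is thus mutually independent of all but $C\rho^{-4n}$ of the others. By the local lemma there is an $S$ for which none occurs.

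Every segment of length $1/\rho$ is pointwise within $2\rho$ of one of the chosen segments. Since $S$ is $\frac32$-Lipschitz, the assertion follows.
\end{proof}

\subsection{Moving volume in prescribed directions}

The next lemma uses rearrangements along lines, as in Knothe \cite{Knothe} and Moser \cite{Moser}.

\begin{lem}\label{lem-volume}
Let $Z\subset\BR^n$ be a bounded open set which meets every segment of length $1/\rho$ in length at most $\rho^{\varepsilon/2-1}$. Let $\phi$ be a smooth function vanishing outside $Z$, with $0\le\phi\le\rho^{-\varepsilon/3}$ and $\norm{\phi}_{C^2}\le\rho^{-3}$. Choose a unit vector $v_z$ for each $z\in\rho^{-1}\BZ^n$ within distance $C/\rho$ of $Z$. Then there is a smooth diffeomorphism
$$T(x)=x+\sum_zt_z(x)\,v_z\qquad\text{with}\qquad|J_T-1-\phi|\le\tfrac12,$$
where $t_z$ is supported in $B(z,C/\rho)$, $|t_z|\le C/\rho$ and $\norm{t_z}_{C^2}\le\rho^{-N}$.
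\end{lem}

\begin{proof}
Use a smooth partition of unity at scale $1/\rho$ to write $\phi=\sum_z\phi_z$, with $\phi_z\ge0$ supported in $B(z,\sqrt n/\rho)$. Near $z$ take coordinates $x=z+y+sv_z$ with $y\perp v_z$. Let $Q_z$ be the cylinder $|y|,|s|<R$, where $R=2\sqrt n/\rho$. Fix a smooth $\zeta\ge0$ with integral $1$ and support in $[-1,1]$, and put
$$g_z(y,s)=\phi_z(y,s)-\rho\,\zeta(\rho s)\int\phi_z(y,u)\,du.$$
This function has compact support in $Q_z$, and integral zero on each line parallel to $v_z$. The hypotheses on $Z$ and $\phi$ give $|g_z-\phi_z|\le C\rho^{\varepsilon/6}$.

Color the points $z$ with $m=m(n)$ colors so that cylinders of the same color are disjoint. Let $h_j$ be $1$ plus the sum of the $g_z$ of color at most $j$. Then $h_0=1$, $h_j\ge\frac12$ and $|h_m-1-\phi|\le\frac12$.

For $z$ of color $j$, define $\sigma_z$ on $Q_z$ by
$$\int_s^{s+\sigma_z(y,s)}h_{j-1}(y,u)\,du=\int_{-R}^sg_z(y,u)\,du.$$
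This is a smooth function with compact support in $Q_z$. Differentiation gives
$$(1+\partial_s\sigma_z)\,h_{j-1}(y,s+\sigma_z)=h_j(y,s).$$
So $T_j=\id+\sum\sigma_zv_z$, summed over color $j$, is a diffeomorphism which preserves each of these cylinders. It satisfies $(h_{j-1}\circ T_j)J_{T_j}=h_j$. Consequently $T=T_1\circ\dots\circ T_m$ has Jacobian $h_m$.

The map $T$ has the required form, with $t_z=\sigma_z\circ T_{j+1}\circ\dots\circ T_m$ for $z$ of color $j$. Each $T_j$ moves points by at most $2R$, which gives the bounds on the support and size of $t_z$. The data in the equation for $\sigma_z$ have $C^2$ norms bounded by a fixed power of $1/\rho$, and $h_{j-1}\ge\frac12$. Implicit differentiation and the chain rule now give the $C^2$ bound, with $N=N(n)$.
\end{proof}

\subsection{The iteration}

\begin{proof}[Proof of Proposition \ref{prop-slow}]
Let $N\ge1$ be as in Lemma \ref{lem-volume}, and put
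$$M=4(n+1)N,\qquad\theta=\frac{\varepsilon}{4nM}.$$
Fix a small radius $r_0$, and let $r_k=\rho^{Mk}r_0$. The number $\rho$ will be chosen last. Until then, constants may depend on the data of the proposition and on $r_0$, but not on $\rho$ or $k$.

For $x\in E_{r_k}$ put $w_k(x)=w(\hat x,r_k)$, where $\hat x$ is a nearest point of $E$. The function $w_k$ varies by a bounded factor on balls of radius $r_k$, and $w_0\asymp1$. On $E_{r_{k+1}}$ we have
\begin{equation}\label{growth}
\rho^{-M\theta'}\lesssim w_{k+1}/w_k\lesssim\rho^{-\varepsilon/(4n)}.
\end{equation}

We construct smooth diffeomorphisms $\alpha_k$ which satisfy, on $E_{r_k}$,
\begin{equation}\label{induction}
\norm{D\alpha_k}\le\rho^{-2N}w_k,\quad C_1^{-1}\le\frac{J_{\alpha_k}}{w_k^n}\le C_1,\quad\norm{D^2\alpha_k}\le\rho^{-4N}\frac{w_k}{r_k}.
\end{equation}
Here $C_1$ is a large constant, fixed before $\rho$. We start with $\alpha_0=\id$.

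Suppose that $\alpha_k$ is given. Conjugate it by a dilation so that $r_{k+1}=\rho$ and $r_k=\rho^{1-M}$. This preserves the form of \eqref{induction}. Consider a ball of radius $\lesssim1/\rho$ at distance $\lesssim1/\rho$ from $E$. On this ball the oscillations of $D\alpha_k$ and $J_{\alpha_k}$ are bounded by constants times
$$\rho^{M-2-4N}w_k\qquad\text{and}\qquad\rho^{M-2-4N-2N(n-1)}w_k^n,$$
respectively. Both exponents are positive. In particular, $J_{\alpha_k}$ varies by a factor of at most $2$ on the ball.

For each $z\in\rho^{-1}\BZ^n$ at distance $\lesssim1/\rho$ from $E$, choose a unit vector $v_z$ with $|D\alpha_k(z)v_z|\le J_{\alpha_k}(z)^{1/n}$. Then
\begin{equation}\label{thin}
|D\alpha_k(y)v_z|\lesssim w_k(y)\qquad\text{if }|y-z|\lesssim1/\rho.
\end{equation}

Let $\{e_i\}$ be a maximal $\rho$-separated subset of $E$. Fix a smooth $\chi\ge0$, equal to $1$ on $B(0,2)$ and supported in $B(0,3)$, and put
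$$\phi_0(x)=\sum_i\frac{w_{k+1}(e_i)^n}{J_{\alpha_k}(e_i)}\,\chi\Big(\frac{x-e_i}\rho\Big).$$
By \eqref{growth} and \eqref{induction}, the coefficients are at least $1$ and are $\lesssim\rho^{-\varepsilon/4}$. On $E_\rho$ we thus have
\begin{equation}\label{phi}
\phi_0\ge1\qquad\text{and}\qquad\phi_0\asymp w_{k+1}^n/J_{\alpha_k},
\end{equation}
with implicit constants independent of $C_1$.

The covering hypothesis allows us to apply Lemma \ref{lem-lines}, with $A$ independent of $\rho$ and $k$. Let $S$ be the resulting map. Apply Lemma \ref{lem-volume} with $Z=S^{-1}(E_{3\rho})$, with $\phi=\phi_0\circ S$ and with the vectors $v_z$. Define
$$\alpha_{k+1}=\alpha_k\circ T\circ S^{-1}.$$
The map $T\circ S^{-1}$ moves points by $\lesssim1/\rho$. It is the identity at distance greater than a constant times $1/\rho$ from $E$, and hence outside $E_{r_k/2}$.

Let $x\in E_{r_k}$ and $y=S^{-1}(x)$. We have
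$$D\alpha_{k+1}(x)=\Big(D\alpha_k(Ty)+\sum_z\big(D\alpha_k(Ty)v_z\big)\otimes\nabla t_z(y)\Big)DS^{-1}(x),$$
and the sum has a bounded number of non-zero terms. By \eqref{thin} and $J_T\ge\frac12$,
\begin{equation}\label{transition}
\norm{D\alpha_{k+1}}\lesssim(\rho^{-2N}+\rho^{-N})\,w_k\quad\text{and}\quad J_{\alpha_{k+1}}\gtrsim w_k^n\qquad\text{on }E_{r_k}.
\end{equation}
For small $\rho$, the lower bound in \eqref{growth} absorbs the implicit constant in the first estimate. This gives the first inequality in \eqref{induction} at level $k+1$.

If $x\in E_\rho$, then $J_T(y)\asymp\phi_0(x)$. By \eqref{phi},
$$J_{\alpha_{k+1}}(x)\asymp J_{\alpha_k}(x)\,\phi_0(x)\asymp w_{k+1}(x)^n.$$
The constants here do not depend on $C_1$, so the second condition in \eqref{induction} holds if $C_1$ was chosen large enough. Finally, on $E_\rho$ the chain rule gives
$$\norm{D^2\alpha_{k+1}}\lesssim\rho^{-2N}\cdot\rho^{M-1-4N}w_k+\rho^{-N}\cdot\rho^{-2N}w_k\lesssim\rho^{-3N}w_k,$$
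which implies the third. The conditions on $\rho$ do not depend on $k$, so the induction is complete.

Now fix $\rho$, and allow constants to depend on it. On $E_{r_k}\setminus E_{r_{k+1}}$, all the maps $\alpha_j$ with $j>k$ agree. By \eqref{induction} and \eqref{transition}, the $\alpha_j$ are uniformly quasiconformal. They equal the identity outside $E_{r_0}$, so a subsequence converges to a quasiconformal homeomorphism $\alpha$. It satisfies $J_\alpha\asymp w_k^n$ on $E_{r_k}\setminus E_{r_{k+1}}$.

Let $x\in E$ and let $r$ be small. Since $E$ is porous, $B(x,r)$ contains a ball $B'$ whose radius and distance from $E$ are both $\asymp r$. The volume of $\alpha(B')$ is $\asymp(r\,w(x,r))^n$. By Lemma \ref{lem-distortion}, it is also $\asymp L_\alpha(x,r)^n$.
\end{proof}

\section{Proofs of the propositions}\label{sec-proofs}

\subsection{The common gauge}

At each scale we let the gauge shrink slightly more slowly than the target and all the sheets of the domain. There are at most $d$ sheets, and the saving from porosity outweighs this factor.

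\begin{proof}[Proof of Proposition \ref{prop-gauge}]
The set $\tilde E=f^{-1}(E)$ is porous by Lemma \ref{lem-porous}. Choose $q_0<q<n$ such that \eqref{packing} holds for both $E$ and $\tilde E$. With $\mu,\nu$ from Lemma \ref{lem-distortion}, put $\gamma=(q-q_0)/(2n\nu)$.

Fix a small $s_0$. Let $s_k=\kappa^ks_0$, where $\kappa\le\frac12$ will be chosen small. Until it is chosen, constants do not depend on $\kappa$. For $y\in E$ put
$$m_k(y)=\max\Big\{\kappa,\ \max_{x\in f^{-1}(y)}\frac{\lambda(x,s_{k+1})}{\lambda(x,s_k)}\Big\}.$$
Then $\kappa\le m_k\le1$, and $m_k\lesssim\kappa^{1/\nu}$ by Lemma \ref{lem-distortion}(1). We use two larger functions:
$$\hat m_k(y)=\sup_{y'\in E}m_k(y')\,\kappa^{|y-y'|/s_{k+1}},\qquad\bar m_k(y)=\sup_{y'\in E,\ |y-y'|\le3s_{k+1}}m_k(y').$$
In the first supremum only points with $|y-y'|\le s_{k+1}$ matter. The function $\log\hat m_k$ is Lipschitz with constant $\log(1/\kappa)/s_{k+1}$.

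Let $\CN_k$ be a maximal $s_k$-separated subset of $E$. Assign to each point of $\CN_{k+1}$ a parent in $\CN_k$ within distance $s_k$.

\begin{claim}
For $y\in\CN_k$, the sum of $\bar m_k(z)^{q_0}$ over the children $z$ of $y$ is $\lesssim1$.
\end{claim}

By \eqref{packing} there are $\lesssim\kappa^{-q_0}$ children. So those with $\bar m_k(z)=\kappa$ contribute $\lesssim1$. For every other child, choose $x_z\in\tilde E$ with
$$|f(x_z)-z|\le3s_{k+1}\qquad\text{and}\qquad\bar m_k(z)\le2\,\frac{\lambda(x_z,s_{k+1})}{\lambda(x_z,s_k)}.$$
The ball $B_z=B(x_z,\lambda(x_z,s_{k+1}))$ is mapped into $B(z,4s_{k+1})$. Hence the balls $B_z$ have bounded overlap, and each lies in one of the at most $d$ components $W$ of $f^{-1}(B(y,4s_k))$. If $B_z\subset W$, then $\diam W\lesssim\lambda(x_z,s_k)$ by Lemma \ref{lem-distortion}(1),(3). Applying \eqref{packing} in each $W$ proves the claim.

Since $\bar m_k\lesssim\kappa^{1/\nu}$, the claim bounds the sum of $(\kappa^{-\gamma}\bar m_k(z))^q$ by a constant times $\kappa^{(q-q_0)/\nu-\gamma n}=\kappa^{\gamma n}$. We now fix $\kappa$ so small that, for all $k$ and $y\in\CN_k$,
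\begin{equation}\label{children}
\sum_{z\text{ child of }y}\big(\kappa^{-\gamma}\bar m_k(z)\big)^q\le\tfrac12,
\end{equation}
and so that $\kappa^{-\gamma}\hat m_k\le\frac12$ everywhere. Define
$$\ell(y,s)=\prod_{j<k}\kappa^{-\gamma}\hat m_j(y)\qquad\text{for }s_{k+1}<s\le s_k.$$

Each factor lies in $[\kappa^{1-\gamma},\frac12]$, which gives (G2) with $b=1-\gamma$. If $|y-y'|\le s_k$, then the logarithms of the products at $y$ and $y'$ differ by at most $\log(1/\kappa)\sum_{j<k}s_k/s_{j+1}\le2\log(1/\kappa)$. This gives (G1). Together with Lemma \ref{lem-distortion}(1),(2), we get (G1) and the upper bound in (G2) for $\tilde\ell$.

For $x\in\tilde E$ and $j\le k$, the definition of $m_i$ gives
$$\frac{\ell(f(x),s_k)}{\ell(f(x),s_j)}\ge\Big(\frac{s_j}{s_k}\Big)^\gamma\frac{\lambda(x,s_k)}{\lambda(x,s_j)}.$$
By Lemma \ref{lem-distortion}(1) it follows that $\tilde\ell(x,s)/\tilde\ell(x,r)\gtrsim(s/r)^{1-\mu\gamma}$ for $s\le r$. So (G2) holds for $\tilde\ell$ as well.

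It remains to prove (G3). Let $z\in\CN_m$ have ancestors $z_j\in\CN_j$, with $z_m=z$. Then $|z-z_{j+1}|\le2s_{j+1}$, so $\hat m_j(z)\le\bar m_j(z_{j+1})$. For $k\le m$ we get
$$\ell(z,s_m)\lesssim\ell(z_k,s_k)\prod_{j=k}^{m-1}\kappa^{-\gamma}\bar m_j(z_{j+1}).$$
Summing generation by generation with \eqref{children}, we obtain
\begin{equation}\label{net}
\sum_{m:\,s_m\le s}\ \sum_{z\in\CN_m\cap B(y,s)}\ell(z,s_m)^q\lesssim\ell(y,s)^q\qquad(y\in E).
\end{equation}

Let $B(x_i,r_i)\subset B(x,r)$ be disjoint balls centered on $\tilde E$. By Lemma \ref{lem-distortion}(3), $f(B(x_i,r_i))$ contains a point $z\in\CN_m$, for some $m$ with $s_m\asymp L_f(x_i,r_i)$ and $s_m\le L_f(x,r)$. Then $\ell(z,s_m)\asymp\tilde\ell(x_i,r_i)$, and each pair $(z,m)$ arises from at most $d$ of the balls. So \eqref{net}, with $y=f(x)$ and $s=L_f(x,r)$, gives (G3) for $\tilde\ell$. The same argument with the identity in place of $f$ gives (G3) for $\ell$.
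\end{proof}

\subsection{Realizing a gauge}

\begin{proof}[Proof of Proposition \ref{prop-realize}]
By (G2) and (G3), $E$ is porous. After a stereographic projection we may thus assume that $E\subset\BR^n$. Condition (G3) persists when $q$ is increased, so we may write $q=n-\varepsilon$ with $0<\varepsilon\le\frac12$. Let $\theta=\theta(n,\varepsilon)$ be as in Proposition \ref{prop-slow}, and choose an integer $m\ge1/(a\theta)$. For $0\le j\le m$ put
$$\ell_j(x,r)=r^{1-j/m}\,\ell(x,r)^{j/m}.$$
For $s\le r$ we have
$$s/r\lesssim\ell_j(x,s)/\ell_j(x,r)\lesssim\ell(x,s)/\ell(x,r)\lesssim(s/r)^a.$$
Each $\ell_j$ therefore satisfies (G1), and (G3) with the same exponent $q$.

We show by induction that there is a quasiconformal $\alpha_j$, equal to the identity outside a compact set, with $L_{\alpha_j}\asymp\ell_j$ on $E$. Take $\alpha_0=\id$. Given $\alpha_j$, let $E'=\alpha_j(E)$.

Consider an $s$-separated set of $k$ points in $E'\cap B(\alpha_j(x),r)$. The preimages of the balls of radius $s/2$ about these points contain disjoint balls, centered on $E$, of $\ell_j$-size $\asymp s$. By Lemma \ref{lem-distortion}, these lie in a ball about $x$ of $\ell_j$-size $\asymp r$. By (G3) we have $ks^q\lesssim r^q$. So $E'$ satisfies the covering hypothesis of Proposition \ref{prop-slow}.

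Define $w$ on $E'$ by
$$w\big(\alpha_j(x),L_{\alpha_j}(x,r)\big)=\big(\ell(x,r)/r\big)^{1/m}.$$
It satisfies (G1) by Lemma \ref{lem-distortion} for $\alpha_j^{-1}$. Let $s\le r$, and put $s'=L_{\alpha_j}(x,s)$ and $r'=L_{\alpha_j}(x,r)$. Then $(r/s)^a\lesssim r'/s'\lesssim r/s$, and (G2) gives
$$(r'/s')^{(1-b)/m}\lesssim\frac{w(\alpha_j(x),s')}{w(\alpha_j(x),r')}\lesssim(r'/s')^{1/(am)}\le(r'/s')^\theta.$$
Proposition \ref{prop-slow} provides a map $\alpha'$ for $E'$ and $w$. By \eqref{chain}, $\alpha_{j+1}=\alpha'\circ\alpha_j$ satisfies $L_{\alpha_{j+1}}\asymp\ell_j\cdot(\ell/r)^{1/m}=\ell_{j+1}$. The map $\alpha_m$ is the one we want.
\end{proof}

\subsection{Bi-Lipschitz approximation}

We use the following consequence of Sullivan's theory, due to Tukia and V\"ais\"al\"a \cite[Lemma 3.9]{TV81}; it is also stated in \cite[Lemma 6.4]{Xie}. A family of embeddings is \emph{solid} if it is relatively compact in the space of embeddings, with the topology of locally uniform convergence.

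\begin{lem}[Tukia--V\"ais\"al\"a]\label{lem-TV}
Let $p\ne4$. Let $U,U',V,W\subset\BR^p$ be bounded open sets with $\overline{U'}\subset U$ and $\overline W\subset V\subset U$, where $V$ and $W$ may be empty. Let $\mathcal F$ be a solid family of embeddings $U\to\BR^p$. For each $\epsilon>0$ there is $\epsilon'>0$, and then for each $L$ there is $L'$, with the following property. Suppose that $g\in\mathcal F$, and that $h\colon V\to\BR^p$ is a locally $L$-bi-Lipschitz embedding with $|h-g|\le\epsilon'$. Then there is an $L'$-bi-Lipschitz embedding $h'\colon U'\to\BR^p$ with $|h'-g|\le\epsilon$ on $U'$ and $h'=h$ on $W\cap U'$.
\end{lem}

The gluing argument below follows \cite{TV81}. We include it because our maps are not globally injective.

\begin{proof}[Proof of Proposition \ref{prop-straighten}]
Cover $\Omega$ by geodesic balls $B_i$ with centers $x_i$ and radii $\kappa\,\delta(x_i)$, where $\kappa$ is small. We may choose the cover so that it splits into finitely many colors $1,\dots,m$, the balls $10B_i$ of each color being disjoint.

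Identify $tB_i$ with $B(0,t)\subset\BR^p$ by rescaled normal coordinates. Near $g(x_i)$ use normal coordinates rescaled by $\delta'(g(x_i))$. Overlapping charts are uniformly bi-Lipschitz related. By local solidity and the Arzel\`a--Ascoli theorem, the restrictions of $g$ to the balls $3B_i$ form a solid family in these charts.

Let $\Omega_j(t)$ be the union of the balls $tB_i$ of color at most $j$, and let $t_j=1+2^{-j}$. We claim that, for every $j$ and $\epsilon>0$, there is a map $h_j$ on $\Omega_j(t_j)$ with the following properties in each chart $3B_i$: it is injective, it is $\epsilon$-close to $g$, and it is locally bi-Lipschitz with a constant independent of $i$. For $j=0$ the domain is empty.

Assume the claim for $j$, and let $B_i$ have color $j+1$. In its chart, $\Omega_j(t_{j+1})\cap2B_i$ has a definite distance from the complement of $\Omega_j(t_j)\cap3B_i$. So there are open sets with
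$$\Omega_j(t_{j+1})\cap2B_i\subset W,\qquad\overline W\subset V\subset\Omega_j(t_j)\cap3B_i,$$
each the interior of a union of cubes from a fixed fine grid. Only finitely many pairs $(V,W)$ occur as $i$ varies. Hence, if $h_j$ is close enough to $g$, Lemma \ref{lem-TV} applies with $U=3B_i$ and $U'=2B_i$, with constants independent of $i$. It gives embeddings $h'_i$ of the balls $2B_i$.

Put $h_{j+1}=h_j$ on $\Omega_j(t_{j+1})$, and $h_{j+1}=h'_i$ on each $t_{j+1}B_i$ of color $j+1$. These definitions agree on overlaps. It remains to check injectivity in a chart. Take two points whose distance is less than a suitable constant, independent of $\epsilon$. Either both lie in one $2B_i$ of color $j+1$, where $h_{j+1}=h_i'$, or both lie in $\Omega_j(t_{j+1})$. In both cases their images are distinct. Points farther apart are separated by $g$ by a definite amount, and so by $h_{j+1}$ if $\epsilon$ is small. This proves the claim.

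Let $h=h_m$, with $\epsilon$ small. By invariance of domain and local solidity, $g(3B_i)$ contains a neighborhood of $g(B_i)$ of definite size. So $\psi=(g|_{3B_i})^{-1}\circ h$ is defined on $B_i$, and it moves each point $x$ by an arbitrarily small fraction of $\delta(x)$. These local definitions agree, by the local injectivity of $g$. If $\psi(x)=\psi(y)$, then $x$ and $y$ lie in a common chart and $h(x)=h(y)$, so $x=y$. Thus $\psi$ is injective and open. It is also proper and maps each component of $\Omega$ into itself, so it is a homeomorphism. Since $g\circ\psi=h$, the bound on the singular values follows by undoing the rescaling.
\end{proof}

\section{Dimension $n=4$}\label{sec-four}

Proposition \ref{prop-straighten} is not available on $\BS^4$. We therefore extend the map first, and approximate afterwards in dimension five.

\begin{proof}[Proof of Theorem \ref{extension} for $n=4$]
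Apply Lemma \ref{lem-rough} with $D=\BS^n$. As in Section \ref{sec-main}, the maps $\alpha$ and $\beta$ have bi-Lipschitz extensions, so it suffices to extend $g$.

Fix a small $t_0>0$. For $x\in\BS^n$ and $0<t\le t_0$ put
$$\tau(x,t)=\Big(\int_{B(x,t)}\Big(1-\frac{|x-y|}t\Big)J_g(y)\,dy\Big)^{1/n}.$$
For $t\ge t_0$ put $\tau(x,t)=\tau(x,t_0)+t-t_0$.

By Lemma \ref{lem-distortion} and the bounded multiplicity of $g$, the integral of $J_g$ over any ball of radius $\asymp t$ inside $B(x,t)$ is $\asymp L_g(x,t)^n$ for $t\le t_0$. Hence $\tau\asymp L_g(x,t)$ in this range. Differentiating under the integral sign, we find that $\tau$ is locally Lipschitz and, almost everywhere,
\begin{equation}\label{tau}
\partial_t\tau\asymp\tau/t,\qquad|\nabla_x\tau|\lesssim\tau/t.
\end{equation}
Moreover $|\tau-t|\lesssim1$. By Lemma \ref{lem-rough}(1), $\tau\asymp t$ whenever $t\ge\delta(x)$.

Define a continuous map $G_0$ of the closed ball by
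$$G_0(e^{-t}x)=e^{-\tau(x,t)}g(x),\qquad G_0(0)=0,\qquad G_0|_{\BS^n}=g.$$
Let $W$ and $W'$ be the complements, in the open ball, of the cones from the origin over $\tilde E$ and $E$. Then $G_0\colon W\to W'$ is a sense-preserving covering.

We compute in the product metric of the coordinates $(x,t)$. The distances from a point and from its image to the boundaries of $W$ and $W'$ are comparable to
$$\sigma=\min\{t,\delta(x)\}\qquad\text{and}\qquad\sigma'=\min\{\tau(x,t),\delta'(g(x))\}.$$
If $t\le\delta(x)$, then $\sigma=t$ and $\sigma'\asymp\tau$. If $t\ge\delta(x)$, then $\sigma'\asymp\sigma$ and $\tau\asymp t$. In both cases
$$\sigma'/\sigma\asymp\tau/t\qquad\text{and}\qquad L_g(x,c\sigma)\asymp\sigma',$$
where $c$ is a small constant.

Rescale the ball of radius $c\sigma$ about $(x,t)$ by $1/\sigma$, and its image by $1/\sigma'$. By Lemma \ref{lem-rough}(3) and Lemma \ref{lem-distortion}(1), the first component of $G_0$ becomes uniformly bi-H\"older in $x$. By \eqref{tau}, the second becomes uniformly Lipschitz in $x$ and uniformly bi-Lipschitz in $t$. So $G_0\colon W\to W'$ is locally solid.

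Let $\psi$ be given by Proposition \ref{prop-straighten} with $p=5$. Extend it by the identity to the closed ball, and put $G=G_0\circ\psi$. This is a continuous extension of $g$. In $W$, its singular values for the product metric are $\asymp\tau/t$. The hyperbolic metric is comparable to $e^{-t}/\min\{t,1\}$ times the product metric. So the hyperbolic singular values of $G$ are comparable to
$$\frac\tau t\cdot e^{t-\tau}\cdot\frac{\min\{t,1\}}{\min\{\tau,1\}}\asymp1.$$

Finally, let $z_0\in\BH^{n+1}\setminus W$. Then $\psi(z_0)=z_0$ and $|\psi(z)-z_0|\lesssim|z-z_0|$. The pointwise Lipschitz constant of $G_0$ at $z_0$, in the hyperbolic metric, is uniformly bounded. For $z_0\ne0$ this follows from Lemma \ref{lem-rough}(1) and \eqref{tau}, and at the origin from $|\tau-t|\lesssim1$. Thus $G$ has bounded pointwise Lipschitz constant everywhere, and so it is Lipschitz. The cone over $\tilde E$ has measure zero, and therefore $G$ is BLD.
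\end{proof}

\begin{thebibliography}{99}

\bibitem{Ahlfors} L. V. Ahlfors, \emph{Extension of quasiconformal mappings from two to three dimensions}, Proc. Nat. Acad. Sci. U.S.A. 51 (1964).

\bibitem{AS} N. Alon and J. H. Spencer, \emph{The probabilistic method}, 3rd ed., Wiley, 2008.

\bibitem{Bishop} C. J. Bishop, \emph{An $A_1$ weight not comparable with any quasiconformal Jacobian}, Contemp. Math. 432 (2007).

\bibitem{BH} M. Bonk and J. Heinonen, \emph{Smooth quasiregular mappings with branching}, Publ. Math. IH\'ES 100 (2004).

\bibitem{Carleson} L. Carleson, \emph{The extension problem for quasiconformal mappings}, in Contributions to analysis, Academic Press, 1974.

\bibitem{DT} G. David and T. Toro, \emph{Reifenberg flat metric spaces, snowballs, and embeddings}, Math. Ann. 315 (1999).

\bibitem{DP} D. Drasin and P. Pankka, \emph{Sharpness of Rickman's Picard theorem in all dimensions}, Acta Math. 214 (2015).

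\bibitem{GW} C.-Y. Guo and M. Williams, \emph{Geometric function theory: the art of pullback factorization}, preprint, 2016.

\bibitem{HR} J. Heinonen and S. Rickman, \emph{Geometric branched covers between generalized manifolds}, Duke Math. J. 113 (2002).

\bibitem{Jones} P. W. Jones, \emph{Factorization of $A_p$ weights}, Ann. of Math. 111 (1980).

\bibitem{Knothe} H. Knothe, \emph{Contributions to the theory of convex bodies}, Michigan Math. J. 4 (1957).

\bibitem{KM} L. V. Kovalev and D. Maldonado, \emph{Mappings with convex potentials and the quasiconformal Jacobian problem}, Illinois J. Math. 49 (2005).

\bibitem{LP} J. Lindquist and P. Pankka, \emph{Vertical quasi-isometries and branched quasisymmetries}, arXiv:1911.12680.

\bibitem{Luukkainen} J. Luukkainen, \emph{Assouad dimension: antifractal metrization, porous sets, and homogeneous measures}, J. Korean Math. Soc. 35 (1998).

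\bibitem{MP} G. Martin and K. Peltonen, \emph{Sto\"ilow factorization for quasiregular mappings in all dimensions}, Proc. Amer. Math. Soc. 138 (2010).

\bibitem{MV} O. Martio and J. V\"ais\"al\"a, \emph{Elliptic equations and maps of bounded length distortion}, Math. Ann. 282 (1988).

\bibitem{Moser} J. Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. 120 (1965).

\bibitem{PS} P. Pankka and J. Souto, \emph{Harmonic extensions of quasiregular maps}, arXiv preprint, 2017.

\bibitem{PW} P. Pankka and J.-M. Wu, \emph{Quasiregular cobordism theorem}, arXiv:1904.09095.

\bibitem{RickmanActa} S. Rickman, \emph{The analogue of Picard's theorem for quasiregular mappings in dimension three}, Acta Math. 154 (1985).

\bibitem{RickmanBook} S. Rickman, \emph{Quasiregular mappings}, Springer, 1993.

\bibitem{Sarvas} J. Sarvas, \emph{The Hausdorff dimension of the branch set of a quasiregular mapping}, Ann. Acad. Sci. Fenn. Ser. A I Math. 1 (1975).

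\bibitem{Sullivan} D. Sullivan, \emph{Hyperbolic geometry and homeomorphisms}, in Geometric topology, Academic Press, 1979.

\bibitem{TV81} P. Tukia and J. V\"ais\"al\"a, \emph{Lipschitz and quasiconformal approximation and extension}, Ann. Acad. Sci. Fenn. Ser. A I Math. 6 (1981), 303--342.

\bibitem{TV82} P. Tukia and J. V\"ais\"al\"a, \emph{Quasiconformal extension from dimension $n$ to $n+1$}, Ann. of Math. 115 (1982), 331--348.

\bibitem{VaisalaBook} J. V\"ais\"al\"a, \emph{Lectures on $n$-dimensional quasiconformal mappings}, Lecture Notes in Math. 229, Springer, 1971.

\bibitem{VaisalaICM} J. V\"ais\"al\"a, \emph{A survey of quasiregular maps in $\BR^n$}, Proceedings of the International Congress of Mathematicians (Helsinki, 1978).

\bibitem{Xie} X. Xie, \emph{Quasiisometries between negatively curved Hadamard manifolds}, J. Lond. Math. Soc. 79 (2009); arXiv:0711.1681.

\end{thebibliography}

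\end{document}
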